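\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Res}{\mathcal{E}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\pmax}{p_{\max}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\diag}{diag}

\title{Maximum Likelihood for Multi-Linear Normal Models\\ in Smoothed Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of computing the maximum likelihood estimator (MLE) of a Kronecker product covariance from tensor-valued data. This is the tensor scaling problem. For three or more modes, no algorithm is known that is polynomial in both the number $N$ of data entries and $\log(1/\eps)$, where $\eps$ is the accuracy, and there are inputs whose solutions have doubly exponential condition number. We prove that an exponentially small amount of noise removes this obstruction. Add Gaussian noise of size $\sigma$ to arbitrary data, of any order, dimensions and sample size for which the MLE is almost surely unique. Then with high probability the MLE can be computed in time polynomial in $N$, $\log(1/\sigma)$ and $\log(1/\eps)$. Consequently, for every input of such a format, one can compute in polynomial time the MLE of an exponentially close input to exponential accuracy. We also prove that the flip-flop algorithm has polynomial smoothed complexity. For fixed order and $N\gtrsim\pmax^{2+c}$, where $\pmax$ is the largest dimension, it needs $(N/\sigma)^{O(1)}\log(1/\eps)$ sweeps. The data need not be normal, separable or nearly balanced.
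\end{abstract}

\section{Introduction}\label{sec:intro}

Repeated images, multi-channel recordings and spatio-temporal measurements are arrays with far more entries than there are subjects. Their covariance is usually modeled as a Kronecker product with one factor per mode (Hoff, 2011). Kapla and Bura (2025) build sufficient dimension reduction for tensor-valued predictors on this model. Their reduction multiplies the factors of the mean by the factors of the precision matrix, so it can be computed only if the latter can. The MLE of these factors has no closed form. In practice it is found by the flip-flop algorithm, which updates one factor at a time (Mardia and Goodall, 1993; Dutilleul, 1999; Manceur and Dutilleul, 2013). Kapla and Bura report that a scheme of this type is fast on raw EEG recordings, for which the model is at best an approximation.

The available theory does not explain such behavior. Computing the MLE is equivalent to \emph{tensor scaling} in invariant theory (Am\'endola et al., 2021). For arbitrary data, alternating minimization balances the mode-wise scatter matrices to accuracy $\eps$ in time polynomial in $1/\eps$ (B\"urgisser et al., 2018). Dependence on $\log(1/\eps)$ is available for two modes (Allen-Zhu et al., 2018). For three modes, the known bounds of that kind are exponential in the dimension (B\"urgisser et al., 2019). Franks and Reichenbach (2021) showed why: there are $p\times p\times p$ inputs of polynomial size whose accurate solutions all have doubly exponential condition number. Criscitiello et al.\ (2026) found a related obstruction for interior point methods.

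Faster guarantees exist under additional assumptions. Franks et al.\ (2026) prove error bounds and linear convergence of flip-flop when the data are drawn from the model and the sample is large enough. He and Cheng (2026) lower the sample size in the error bounds to $N\gtrsim r^2\pmax^2$ for $r$ modes. For two modes, Kwok et al.\ (2019) prove linear convergence for nearly balanced inputs with a spectral gap. The closest use of random perturbations is by Kwok et al.\ (2018), who perturb nearly balanced frames in order to solve the Paulsen problem.

We consider \emph{arbitrary} data that are observed with a small Gaussian error. This is the smoothed model of Spielman and Teng (2004). Our main contributions are
(i) a polynomial bound on the logarithm of the condition number of the MLE, valid for every format in which the MLE is almost surely unique, and for exponentially small noise,
(ii) a randomized polynomial-time algorithm that solves every instance of such a format up to exponentially small backward and forward error,
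(iii) a polynomial smoothed bound, with linear convergence, for the flip-flop algorithm, and
(iv) versions of these bounds that hold uniformly over the mean parameters of the generalized multi-linear model.

To illustrate, take a single $p\times p\times p$ array of norm one, such as a three-dimensional image or the array of Franks and Reichenbach. After noise of size $2^{-p}$ is added, a trust region method finds the first $p$ digits of the MLE in time polynomial in $p$. After noise of size $p^{-10}$ is added, flip-flop finds them in polynomially many sweeps.

Two arguments give these results. The first counts the ill-conditioned scalings that could shrink a Gaussian tensor. An inequality for the energy distance shows that there are too few of them, and the castling transform extends this to all formats. The second shows that a perturbed tensor is not small on any block with more entries than free parameters. It then passes a bound on the singular values of the MLE from the middle of the spectrum to its ends.

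Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:problem} states the problem and Section~\ref{sec:model} the smoothed model. Section~\ref{sec:mle} describes the algorithms and bounds their cost by one measure of conditioning. The main results are in Section~\ref{sec:stat}, and Section~\ref{sec:discussion} lists what remains open. All proofs are in Appendix~\ref{app:proofs}.

\section{Notation}\label{sec:notation}

A \emph{format} $(p_1,\ldots,p_r;n)$ consists of mode dimensions $p_k\ge2$ and a sample size $n$. We stack the observations into a real tensor $\X$ of dimension $p_1\times\cdots\times p_r\times n$. It has $N=np_1\cdots p_r$ entries, and $\pmax=\max_kp_k$. The $k$-mode product is $\times_k$, and $\X_{(k)}$ is the $p_k\times N/p_k$ unfolding. We write $\|\cdot\|$ for the Frobenius norm and $\cond(\cdot)$ for the ratio of the largest to the smallest singular value. The tensor $\G$ has independent standard normal entries. The letter $C$ denotes an absolute constant that may change from line to line, unless a dependence is stated.

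Let $\mathbb{G}$ be the group of tuples $A=(A_1,\ldots,A_r)$ of real $p_k\times p_k$ matrices with $|\det A_k|=1$. It acts by $A\X=\X\times_1A_1\cdots\times_rA_r$. Put
\[
D(A)=\sum_{k=1}^r\log\cond(A_k),\qquad d(A,B)=D(AB^{-1}).
\]
Thus $e^{D(A)}$ is the condition number of $\bigotimes_kA_k$. The function $d$ is symmetric and satisfies the triangle inequality. It vanishes exactly when $A_k^TA_k=B_k^TB_k$ for all $k$.

A \emph{direction} is a tuple $H=(H_1,\ldots,H_r)$ of symmetric matrices with trace zero. We set $\|H\|^2=\sum_k\|H_k\|^2$ and $|H|=\sum_k(\lambda_{\max}(H_k)-\lambda_{\min}(H_k))$. Then
\begin{equation}\label{eq:norms}
\sum_k\|H_k\|_\op\le|H|\le\sqrt{2r}\,\|H\|,\qquad \|H\|\le\sqrt{\pmax}\,|H|.
\end{equation}
By the polar decomposition, any $B\in\mathbb{G}$ equals $e^HA$ up to orthogonal factors on the left, for a direction with $|H|=d(A,B)$.

\section{Problem Formulation}\label{sec:problem}

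Let $x_1,\ldots,x_n$ be the vectorized observations. The centered multi-linear normal log-likelihood is $\frac n2\log\det\Omega-\frac12\sum_ix_i^T\Omega x_i$, where $\Omega$ is a Kronecker product of positive definite matrices. Write $\Omega=\tau\bigotimes_{k=r}^1A_k^TA_k$ with $A\in\mathbb{G}$. The best $\tau$ gives
\[
\Omega(A)=\frac{N}{\|A\X\|^2}\bigotimes_{k=r}^{1}A_k^TA_k ,
\]
and the log-likelihood becomes $-Nf(A)$ plus a constant, where
\[
f(A)=\log\|A\X\|.
\]
So the MLE is $\hat\Omega=\Omega(\hat A)$ for a minimizer $\hat A$ of $f$. We write $f^*=\inf f$. We call $A$ \emph{$\eps$-accurate} if $d(A,\hat A)\le\eps$. This implies $e^{-4\eps}\hat\Omega\preceq\Omega(A)\preceq e^{4\eps}\hat\Omega$.

\begin{definition}[Regular format]
A format is \emph{regular} if the MLE exists and is unique for Lebesgue almost every $\X$.
\end{definition}

Derksen et al.\ (2022, Theorems 1.1 and 1.5) determined all regular formats. For example, $(p,p,p;1)$ is regular for $p\ge3$. We use two consequences of their classification. The MLE exists almost surely if $N\ge2\pmax^2$. The formats $(p,p;2)$ and $(p,p,2;1)$ are not regular for any $p\ge2$.

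\section{The Smoothed Multi-Linear Model}\label{sec:model}

We assume only that
\begin{equation}\label{eq:model}
\X=\X_0+\sigma\G,\qquad \|\X_0\|\le1,\qquad 0<\sigma\le1/2 .
\end{equation}
The tensor $\X_0$ is arbitrary. It may be random if it is independent of $\G$. The bound on its norm only fixes the unit of measurement. In particular, the likelihood of Section~\ref{sec:problem} may be misspecified in any way, and $\X_0$ itself need not have an MLE.

The following quantity governs the cost of estimation.

\begin{definition}[Likelihood radius]
Let $\Lev(\X)=\{A\in\mathbb{G}:f(A)\le f^*+1/N\}$ be the set of parameters whose log-likelihood is within one unit of the supremum. The \emph{likelihood radius} is
\[
R(\X)=\sup_{A\in\Lev(\X)}D(A),
\]
with $R(\X)=\infty$ if $f^*=-\infty$.
\end{definition}

A small radius means both that the MLE is well conditioned and that the likelihood is not flat around it. The radius is finite exactly when the MLE exists and is unique (Lemma~\ref{lem:growth}).

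\section{Maximum Likelihood Estimation}\label{sec:mle}

\subsection{The Flip-Flop Algorithm}

Given $A$, let $\Y=A\X/\|A\X\|$ and let
\[
\rho_k=p_k\,\Y_{(k)}\Y_{(k)}^T
\]
be the $k$th mode-wise scatter matrix, which has trace $p_k$. Minimizing $f$ over $A_k$ alone gives the update
\[
A_k\leftarrow\det(\rho_k)^{1/(2p_k)}\rho_k^{-1/2}A_k .
\]
If $\mu_1,\ldots,\mu_{p_k}$ are the eigenvalues of $\rho_k$, it lowers $f$ by
\begin{equation}\label{eq:decrease}
\Delta_k=-\frac{\log\det\rho_k}{2p_k}=\frac1{2p_k}\sum_i(\mu_i-1-\log\mu_i).
\end{equation}
A \emph{sweep} applies this update for $k=1,\ldots,r$, recomputing $\Y$ each time.

\subsection{A Trust Region Method}

For a direction $H$, let $g(H)$ and $Q(H)$ be the first and second derivatives of $t\mapsto f(e^{tH}A)$ at zero. With $\mathcal{Z}=\sum_k\Y\times_kH_k$, they are
\[
g(H)=\langle\Y,\mathcal{Z}\rangle,\qquad Q(H)=2\|\mathcal{Z}\|^2-2g(H)^2\ge0 .
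\]
A \emph{step} minimizes the convex quadratic $g(H)+Q(H)$ over the ball $\|H\|\le1/(6\sqrt r)$ and replaces $A$ by $e^HA$. This is the second-order method of Allen-Zhu et al.\ (2018) and B\"urgisser et al.\ (2019).

The next theorem adapts the analyses in those papers and in B\"urgisser et al.\ (2018) to the likelihood radius. We include a proof to keep the paper self-contained.

\begin{theorem}[Convergence]\label{thm:conv}
Let $R=R(\X)<\infty$ and $0<\eps\le1/2$.
\begin{itemize}
\item[(a)] Started at $A^0$, flip-flop is $\eps$-accurate after $CN^3e^{9R}\bigl(D(A^0)+\log(1/\eps)\bigr)$ sweeps.
\item[(b)] Started at the identity, the trust region method is $\eps$-accurate after $CN^2(R+1)^2\bigl(R+\log(1/\eps)\bigr)$ steps.
\end{itemize}
\end{theorem}

The trust region method is therefore efficient when $R$ is polynomial, and flip-flop is efficient when $R$ is logarithmic. We prove bounds of both kinds.

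\section{Statistical Properties}\label{sec:stat}

\subsection{All Regular Formats}

\begin{theorem}[Polynomial radius]\label{thm:all}
There is an absolute constant $C$ such that, for every regular format, every $\X$ as in \eqref{eq:model} and every $0<\delta<1$, with probability at least $1-\delta$,
\[
R(\X)\le CN^5\log\frac1{\sigma\delta}.
\]
On this event, the trust region method is $\eps$-accurate after a number of steps that is polynomial in $N$, $\log(1/\sigma)$, $\log(1/\delta)$ and $\log(1/\eps)$.
\end{theorem}

The order $r$ is unrestricted, and the theorem holds at the smallest sample size that makes the MLE almost surely unique. Because the dependence on $\sigma$ is logarithmic, the algorithm can add the noise itself. Banks et al.\ (2023) use noise in this way to diagonalize matrices. The result is a guarantee for every input.

\begin{corollary}[Backward stable tensor scaling]\label{cor:backward}
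There is a randomized algorithm with the following property. It receives any nonzero rational tensor $\X_0$ of regular format and rational $\eps,\delta\in(0,1/2]$. It runs in time polynomial in the length of its input, and hence depends on the accuracy only through $\log(1/\eps)$. With probability at least $1-\delta$, it returns a rational tensor $\X'$ and rational Kronecker factors of a matrix $\tilde\Omega$ such that $\X'$ has a unique MLE $\hat\Omega'$ and
\[
\|\X'-\X_0\|\le\eps\|\X_0\|,\qquad e^{-\eps}\hat\Omega'\preceq\tilde\Omega\preceq e^{\eps}\hat\Omega'.
\]
\end{corollary}

\subsection{Smoothed Complexity of Flip-Flop}

\begin{theorem}[Logarithmic radius]\label{thm:ff}
Let $\X$ be as in \eqref{eq:model} and $0<\delta<1$.
\begin{itemize}
\item[(a)] For every $r\ge2$ and $c>0$ there is $C=C(r,c)$ such that, if $N\ge C\pmax^{2+c}$, then with probability at least $1-\delta$,
\[
R(\X)\le C\log\frac N{\sigma\delta}.
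\]
On this event, flip-flop is $\eps$-accurate after $(N/\sigma\delta)^{C}\bigl(D(A^0)+\log(1/\eps)\bigr)$ sweeps, for every start $A^0$ and every $\eps\le1/2$.
\item[(b)] If $r=2$ and $N\ge C\pmax^2$, the same holds with the constant in both conclusions replaced by
\[
C\Bigl(1+\frac{\log\pmax}{\log(N/\pmax^2)}\Bigr),
\]
where $C$ is now absolute.
\end{itemize}
\end{theorem}

No MLE exists when $N<\pmax^2$, so the exponent $2$ in (a) cannot be lowered. Part (a) covers a single large array with three or more modes of comparable size. Part (b) gives a quasi-polynomial bound for matrices at a constant multiple of the minimal sample size.

\begin{remark}
For flip-flop, a power of $1/\sigma$ is necessary. Let $\X_0$ be the $p\times p\times p$ diagonal tensor with diagonal entries $p^{-1/2}$. It is fixed by $A^1=(E,E^{-1},I)$ for any positive diagonal $E\ne I$ of determinant one, and both $I$ and $A^1$ minimize $\|A\X_0\|$. Fix $p$ and $E$, and keep $\|\G\|$ bounded. Within a bounded distance of these points, the functions $f$ and $\rho_k$ for $\X$ and for $\X_0$ differ by $O(\sigma)$. Flip-flop never increases $f$, so an iterate in this region, from either start, is within $O(\sigma)$ of optimal for $\X_0$. By \eqref{eq:decrease}, $\rho_k=I+O(\sqrt\sigma)$, and each update moves a distance $O(\sqrt\sigma)$. The MLE of $\X$ is at distance at least $d(I,A^1)/2$ from one of the two starts. From that start, at least a constant times $\sigma^{-1/2}$ sweeps are needed.
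\end{remark}

\subsection{The Generalized Multi-Linear Model}

In the normal model of Kapla and Bura (2025), the mean of an observation is an intercept plus a multi-linear image of $q$ known functions of the response. Condition on the responses. Choose an orthonormal basis of $\mathbb{R}^n$ whose last $n-q-1$ vectors are orthogonal to these $q+1$ regressors. In this basis, the last $n-q-1$ slices of the residual tensor do not depend on the mean parameters. They again satisfy \eqref{eq:model} if the data do. The following corollary therefore applies to the maximization over the Kronecker covariance for all mean parameters at once, including ones computed from the data.

\begin{corollary}[Uniformity in the mean]\label{cor:gmlm}
Let $\X$ be as in \eqref{eq:model}, with $N$ entries. With probability at least $1-\delta$, the following holds for every $K\ge1$ and every tensor $\Res$ with $\|\Res\|\le K$ that is obtained by appending observations to $\X$. If the format of $\X$ is regular, then $R(\Res)\le CN^{11}\log^2(K/\sigma\delta)$. If it satisfies a hypothesis of Theorem~\ref{thm:ff}, then $R(\Res)$ obeys the corresponding bound with $\log(NK/\sigma\delta)$ in place of $\log(N/\sigma\delta)$.
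\end{corollary}

\section{Discussion}\label{sec:discussion}

We have shown that the Kronecker covariance MLE can be computed to high precision in polynomial time, for any data of regular format, once an exponentially small backward error is allowed. In a wide range of formats, polynomially small noise is enough to make the algorithm used in practice efficient.

Several questions are not settled here. Corollary~\ref{cor:backward} does not compute the MLE of the unperturbed input, and it does not decide whether the likelihood of that input is bounded. The latter is the null cone problem for tensors. We treat real data and regular formats only. For flip-flop, we do not know whether the bound in Theorem~\ref{thm:ff}(b) can be made polynomial, and closer to the existence threshold we prove a polynomial bound only for the trust region method. The constants and exponents are not optimized and are too large to predict running times.

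Corollary~\ref{cor:gmlm} concerns exact maximization over the covariance. It does not address the non-convex optimization over the mean, or the moment-based covariance update that Kapla and Bura use for speed.

\section*{References}
\begingroup
\small
\setlength{\parindent}{0pt}
\setlength{\parskip}{2pt}

Allen-Zhu, Z., Garg, A., Li, Y., Oliveira, R. and Wigderson, A. (2018). Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. \emph{Proc.\ STOC}.

Am\'endola, C., Kohn, K., Reichenbach, P. and Seigal, A. (2021). Invariant theory and scaling algorithms for maximum likelihood estimation. \emph{SIAM J.\ Appl.\ Algebra Geom.} 5.

Banks, J., Garza-Vargas, J., Kulkarni, A. and Srivastava, N. (2023). Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found.\ Comput.\ Math.} 23.

Benoist, Y. and Kobayashi, T. (2015). Tempered reductive homogeneous spaces. \emph{J.\ Eur.\ Math.\ Soc.} 17.

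B\"urgisser, P., Franks, C., Garg, A., Oliveira, R., Walter, M. and Wigderson, A. (2019). Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. \emph{Proc.\ FOCS}.

B\"urgisser, P., Garg, A., Oliveira, R., Walter, M. and Wigderson, A. (2018). Alternating minimization, scaling algorithms, and the null-cone problem from invariant theory. \emph{Proc.\ ITCS}.

Businger, P. and Golub, G. H. (1965). Linear least squares solutions by Householder transformations. \emph{Numer.\ Math.} 7.

Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb{R}^n$. \emph{Math.\ Res.\ Lett.} 8.

Criscitiello, C., Nieuwboer, H. and Walter, M. (2026). Negative curvature obstructs the existence of good barriers for interior-point methods. arXiv:2604.07319.

Derksen, H., Makam, V. and Walter, M. (2022). Maximum likelihood estimation for tensor normal models via castling transforms. \emph{Forum Math.\ Sigma} 10. Theorem numbers refer to arXiv:2011.03849.

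Dutilleul, P. (1999). The MLE algorithm for the matrix normal distribution. \emph{J.\ Stat.\ Comput.\ Simul.} 64.

Franks, C., Oliveira, R., Ramachandran, A. and Walter, M. (2026). Near optimal sample complexity for matrix and tensor normal models via geodesic convexity. arXiv:2110.07583.

Franks, C. and Reichenbach, P. (2021). Barriers for recent methods in geodesic optimization. \emph{Proc.\ CCC}. arXiv:2102.06652.

He, H. and Cheng, G. (2026). Tensor-normal maximum likelihood estimation at the operator-norm sample threshold. arXiv:2608.10488.

Hoff, P. D. (2011). Separable covariance arrays via the Tucker product, with applications to multivariate relational data. \emph{Bayesian Anal.} 6.

Kapla, D. and Bura, E. (2025). Generalized multi-linear models for sufficient dimension reduction on tensor valued predictors. arXiv:2502.20216.

Kwok, T. C., Lau, L. C., Lee, Y. T. and Ramachandran, A. (2018). The Paulsen problem, continuous operator scaling, and smoothed analysis. \emph{Proc.\ STOC}.

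Kwok, T. C., Lau, L. C. and Ramachandran, A. (2019). Spectral analysis of matrix scaling and operator scaling. \emph{Proc.\ FOCS}.

Manceur, A. M. and Dutilleul, P. (2013). Maximum likelihood estimation for the tensor normal distribution: algorithm, minimum sample size, and empirical bias and dispersion. \emph{J.\ Comput.\ Appl.\ Math.} 239.

Mardia, K. V. and Goodall, C. R. (1993). Spatial-temporal analysis of multivariate environmental monitoring data. In \emph{Multivariate Environmental Statistics}. North-Holland.

Sato, M. and Kimura, T. (1977). A classification of irreducible prehomogeneous vector spaces and their relative invariants. \emph{Nagoya Math.\ J.} 65.

Spielman, D. A. and Teng, S.-H. (2004). Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J.\ ACM} 51.

Sz\'ekely, G. J. and Rizzo, M. L. (2013). Energy statistics: a class of statistics based on distances. \emph{J.\ Statist.\ Plann.\ Inference} 143.
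\endgroup

\appendix
\section{Proofs}\label{app:proofs}

We begin with two deterministic lemmas. Fix $A$ and a direction $H$, and let $\varphi(t)=f(e^{tH}A)$. In the eigenbases of the $H_k$,
\[
\varphi(t)=\varphi(0)+\tfrac12\log\sum_wy_w^2e^{2th_w},
\]
where the $y_w$ are the entries of $\Y$. The numbers $h_w$ lie in an interval of length $|H|$ that contains zero. The first three derivatives of $\varphi$ are the mean, twice the variance and four times the third central moment of $h$ under a tilted distribution. Hence
\begin{equation}\label{eq:robust}
|\varphi'|\le|H|,\qquad\varphi''\ge0,\qquad|\varphi'''|\le2|H|\varphi''.
\end{equation}
In particular, $f$ is $1$-Lipschitz with respect to $d$.

\begin{lemma}\label{lem:growth}
The radius $R=R(\X)$ is finite if and only if the MLE exists and is unique. In that case, with $\lambda=e^{-4R}/N$ and $d=d(A,\hat A)$,
\begin{equation}\label{eq:growth}
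f(A)-f^*\ge\lambda\min(d,d^2),\qquad\text{and}\qquad f(A)-f^*\ge\frac{d}{2RN}\quad\text{if }d\ge2R.
\end{equation}
\end{lemma}

\begin{proof}
Suppose the MLE is unique. Then $f-f^*$ has a positive minimum on the compact set $\{d(\cdot,\hat A)=1\}$. By convexity it grows at least linearly beyond this set, so $R<\infty$.

Conversely, if $R<\infty$, then $\Lev(\X)$ is compact and contains a minimizer $\hat A$. Let $|H|=1$ and $\psi(t)=f(e^{tH}\hat A)-f^*$. For $t>2R$ we have $D(e^{tH}\hat A)>R$, so $\psi(2R)\ge1/N$. Convexity gives the second inequality. By \eqref{eq:robust}, for $t\ge0$,
\[
\tfrac14\psi''(0)(e^{-2t}-1+2t)\le\psi(t)\le\tfrac14\psi''(0)e^{2t}.
\]
The upper bound at $t=2R$ gives $\psi''(0)\ge4\lambda$. Since $e^{-2t}-1+2t\ge\min(t,t^2)$, the lower bound gives the first inequality, and with it uniqueness.
\end{proof}

\begin{lemma}\label{lem:marginal}
Suppose $f^*>-\infty$ and $A\in\Lev(\X)$. Then the eigenvalues of every $\rho_k$ lie in $[1/7,4]$, and
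\begin{equation}\label{eq:modeone}
\log\cond(A_1)\le\sum_{k\ge2}\log\cond(A_k)+\log\cond(\X_{(1)})+2 .
\end{equation}
\end{lemma}

\begin{proof}
Every unfolding has full row rank, since otherwise $f^*=-\infty$. So $N\ge p_k^2\ge2p_k$. As $\Delta_k\le1/N$, formula \eqref{eq:decrease} gives $\mu_i-1-\log\mu_i\le1$, which forces $\mu_i\in[1/7,4]$.

Let $B=I_n\otimes A_r\otimes\cdots\otimes A_2$ and $M=\X_{(1)}B^TB\X_{(1)}^T$. The matrix $\rho_1$ is proportional to $A_1MA_1^T$. Therefore $\cond(A_1)^2\le\cond(\rho_1)\cond(M)\le28\cond(B)^2\cond(\X_{(1)})^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Write $u=f(A)-f^*$ and $d=d(A,\hat A)$. By \eqref{eq:growth}, $u\le\lambda\eps^2$ implies $d\le\eps$. Neither method increases $u$.

(a) Let $\Y^0,\ldots,\Y^r$ be the unit tensors met in one sweep, and let $\Delta=\sum_k\Delta_k$. Since $\Y^k=\Y^{k-1}\times_k\rho_k^{-1/2}$,
\[
\|\Y^k-\Y^{k-1}\|^2=\frac1{p_k}\sum_i(1-\sqrt{\mu_i})^2\le2\Delta_k .
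\]
Thus $\|\Y^k-\Y^0\|\le\sqrt{2r\Delta}$. The $k$th scatter matrix of $\Y^k$ is the identity, so $\langle\Y^k,\Y^k\times_kH_k\rangle=0$ for every direction $H$. At the start of the sweep we therefore have
\[
|g(H)|\le\sum_k2\|H_k\|_\op\|\Y^k-\Y^0\|\le\sqrt{8r\Delta}\,|H| .
\]
Convexity along the direction to $\hat A$ gives $u\le\sqrt{8r\Delta}\,d$. Together with \eqref{eq:growth}, this yields
\[
\Delta\ge\frac{\lambda\min(\lambda,u)}{8r}.
\]
Initially $u\le D(A^0)+R$. After $8r(D(A^0)+R)/\lambda^2+1$ sweeps we have $u\le\lambda$. After a further $(16r/\lambda)\log(1/\eps)+1$ sweeps we have $u\le\lambda\eps^2$.

(b) By \eqref{eq:norms}, every $H$ in the trust region has $|H|\le1/4$. For such $H$, \eqref{eq:robust} gives
\[
g(H)+\tfrac14Q(H)\le f(e^HA)-f(A)\le g(H)+Q(H).
\]
The trust region contains all $H$ with $|H|\le1/(6\sqrt N)$, because $r\pmax\le N$. Throughout, $u\le R$, so $d\le2N(R+1)^2$ by \eqref{eq:growth}. Let $H^*$ be the direction to $\hat A$ and $s=1/(12N^{3/2}(R+1)^2)$. Then $H'=sH^*$ lies in the trust region, and convexity gives $g(H')+Q(H')/4\le-su$. The value of $g+Q$ at $H'/4$ is one quarter of the left side. So one step gives
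\begin{equation}\label{eq:contract}
u_{\mathrm{new}}\le(1-s/4)\,u ,
\end{equation}
and $(4/s)\log\bigl((R+1)/(\lambda\eps^2)\bigr)$ steps suffice.
\end{proof}

The next three lemmas prepare the proof of Theorem~\ref{thm:all}. For a random variable $Z$, let $\|Z\|_{\psi_1}=\inf\{s>0:\E e^{|Z|/s}\le2\}$. This is a norm, and $\Prob(|Z|>t)\le2\exp(-t/\|Z\|_{\psi_1})$. Conversely, if $\Prob(|Z|>t)\le2e^{-t/s}$ for all $t\ge t_0$, then $\|Z\|_{\psi_1}\le C(s+t_0)$. We use repeatedly that $\Prob(|a+\xi|\le s)\le s$ for a standard normal $\xi$ and any real $a$.

If $p_1\le N/p_1$, each row of $\G_{(1)}$ is at distance stochastically at least $|\xi|$ from the span of the others. The smallest singular value is at least $p_1^{-1/2}$ times the least of these distances. With Markov's inequality for $\|\G\|^2$, this gives
\begin{equation}\label{eq:wishart}
\Prob\bigl(\log\cond(\G_{(1)})>t\bigr)\le2N^2e^{-t/2},\qquad\|\log\cond(\G_{(1)})\|_{\psi_1}\le C\log N .
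\end{equation}

For a non-increasing vector $\eta\in\mathbb{Z}^p$, let
\[
\Gamma(\eta)=\frac1{p^2}\sum_{i,j}|\eta(i)-\eta(j)|
\]
be its Gini mean difference.

\begin{lemma}\label{lem:net}
For each non-increasing $\eta\in\mathbb{Z}^p$ there is a set $\mathcal{N}(\eta)$ of at most $(3p)^{p^2}\exp(p^2\Gamma(\eta)/2)$ matrices with the following properties. Each has the form $\diag(e^\eta)\,T\,\Pi$, with $T$ unit upper triangular and $\Pi$ a permutation matrix. For every $p\times p$ matrix $A$ with $|\det A|=1$, there are $\eta$ with mean in $(-1,0]$ and $A'\in\mathcal{N}(\eta)$ such that
\[
\|A'A^{-1}\|_\op\le p,\qquad|\eta(1)-\eta(p)-\log\cond(A)|\le4p .
\]
\end{lemma}

\begin{proof}
Put $h_{ij}=e^{\eta(j)-\eta(i)}\le1$ for $i<j$. Let $\mathcal{N}(\eta)$ consist of the matrices $\diag(e^\eta)T'\Pi$ with $T'$ unit upper triangular and $T'_{ij}\in h_{ij}\mathbb{Z}\cap[-p,p]$. There are at most $p!\prod_{i<j}(3p/h_{ij})$ of them, which is within the stated bound.

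QR factorization with column pivoting (Businger and Golub, 1965) writes $A=O\diag(e^\tau)T\Pi$. Here $O$ is orthogonal, $\tau$ is non-increasing with sum zero, and $T$ is unit upper triangular with $|T_{ij}|\le1$. Let $\eta=\lfloor\tau\rfloor$. The entries of $T^{-1}$ are at most $2^p$ in absolute value, so $\cond(T)\le e^{3p}$. This proves the claim about $\cond(A)$.

We choose a unit upper triangular $E$ with $|E_{ij}|\le h_{ij}$ and $(ET)_{ij}\in h_{ij}\mathbb{Z}$ for $i<j$. This can be done from left to right in each row, because $(ET)_{ij}$ equals $E_{ij}$ plus terms that involve only earlier entries of that row. The entries of $T'=ET$ are at most $p$ in absolute value. For $A'=\diag(e^\eta)T'\Pi$,
\[
A'A^{-1}=\bigl(\diag(e^\eta)E\diag(e^{-\eta})\bigr)\diag(e^{\eta-\tau})\,O^T .
\]
The first factor has entries of absolute value at most one, and the other two have operator norm at most one.
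\end{proof}

The following count sets the probability that a scaling shrinks $\G$ against the number of such scalings. It is a quantitative form of the comparison between the weights of a representation and the roots of the group, as used, for example, by Benoist and Kobayashi (2015).

\begin{lemma}\label{lem:reduced}
Consider a format with $r\ge2$, $p_1\ge\cdots\ge p_r$ and
\begin{equation}\label{eq:reduced}
N\ge2p_1^2,\qquad N>2\sum_{k\ge2}p_k^2 .
\end{equation}
Then $\|R(\G)\|_{\psi_1}\le CN^2\log^2N$.
\end{lemma}

\begin{proof}
Almost surely $f^*>-\infty$. Let $t\ge C_1N^2\log N$ for a large absolute constant $C_1$. By \eqref{eq:wishart} and Gaussian concentration, the event
\[
\|\G\|\le t,\qquad\log\cond(\G_{(1)})\le t
\]
fails with probability at most $e^{-t/4}$. We work on this event.

Let $A\in\Lev(\G)$. Apply Lemma~\ref{lem:net} to each $A_k$ to obtain $\eta_k$ and $A_k'$, and let
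\[
h=\max_{k\ge2}\bigl(\eta_k(1)-\eta_k(p_k)\bigr).
\]
If $h<t$, then \eqref{eq:modeone} gives $D(A)\le10rt$. We show that, with high probability, no $A\in\Lev(\G)$ has $h\ge t$.

Fix an integer $h\ge t$. By \eqref{eq:modeone}, all entries of $\eta_1,\ldots,\eta_r$ are at most $10Nh$ in absolute value. Since $\sum_kp_k\le N$, there are at most $(21Nh)^N$ choices of $\eta=(\eta_1,\ldots,\eta_r)$. Write $\Gamma_k=\Gamma(\eta_k)$. By \eqref{eq:reduced}, $\sum_kp_k^2\le N$. So for each $\eta$ the number of tuples $A'$ is at most
\begin{equation}\label{eq:count}
(3N)^N\exp\Bigl(\frac12\sum_kp_k^2\Gamma_k\Bigr).
\end{equation}
Since $f(A)\le f(I)+1$, the tuple $A'$ satisfies $\|A'\G\|\le p_1\cdots p_r\|A\G\|\le eNh$.

We bound the probability of this inequality for a fixed $A'$. A Kronecker product of unit upper triangular matrices is unit upper triangular. Hence, in a suitable order and given the preceding entries, the entry of $A'\G$ with mode indices $(i_1,\ldots,i_r)$ is a shifted standard normal variable times $\exp(\sum_k\eta_k(i_k))$. Let $S=\sum_k\eta_k(I_k)$ for independent uniform indices $I_k$, and let $S_+=\max(S,0)$. Then
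\begin{equation}\label{eq:smallball}
\Prob(\|A'\G\|\le eNh)\le(eNh)^N\exp(-N\,\E S_+).
\end{equation}

For independent integrable real variables $U,V$ with independent copies $U',V'$, the energy distance is nonnegative (Sz\'ekely and Rizzo, 2013):
\[
2\E|U-V|-\E|U-U'|-\E|V-V'|=2\int(F_U-F_V)^2\ge0 ,
\]
where $F_U$ and $F_V$ are the distribution functions. Take $U=\eta_1(I_1)$ and $V=-\sum_{k\ge2}\eta_k(I_k)$. By Jensen's inequality, $\E|V-V'|\ge\Gamma_*:=\max_{k\ge2}\Gamma_k$. As $\E S>-r$,
\[
\E S_+=\tfrac12(\E|S|+\E S)\ge\tfrac14(\Gamma_1+\Gamma_*)-\tfrac r2 .
\]
By \eqref{eq:reduced}, and because $N$ and the $p_k$ are integers,
\[
\frac12\sum_kp_k^2\Gamma_k-\frac N4(\Gamma_1+\Gamma_*)\le-\frac{\Gamma_*}4\le-\frac hN .
\]
The last step uses $\Gamma_k\ge2(\eta_k(1)-\eta_k(p_k))/p_k^2$ and $p_k^2\le N/2$.

Now multiply \eqref{eq:count}, \eqref{eq:smallball} and the number of choices of $\eta$, and note that $e^{r/2}\le N$. The probability that the value $h$ occurs is at most $(CNh)^{4N}e^{-h/N}$. For large $C_1$, the sum over $h\ge t$ is at most $e^{-t/(2N)}$. Thus $\Prob(R(\G)>10rt)\le2e^{-t/(2N)}$, and the lemma follows from $r\le\log_2N$.
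\end{proof}

The remaining formats are reached by the castling transform of Sato and Kimura (1977). Derksen et al.\ (2022) used it to decide whether the MLE exists. We need its effect on the radius. Define
\[
W(\X)=\sup_{A\in\Lev(\X)}\ \max_k\frac{\log\cond(A_k)}{(p_k-1)^2}.
\]
The weights are chosen so that castling costs only an additive term.

\begin{lemma}\label{lem:castle}
Consider a regular format with $r\ge2$ and $p_1\ge\cdots\ge p_r$. Let $m=N/p_1$, and suppose $m/2<p_1<m$. Then the format $(m-p_1,p_2,\ldots,p_r;n)$ is regular, where a mode of dimension one is deleted. A standard Gaussian tensor $\G'$ of this format can be coupled with $\G$ so that
\[
W(\G)\le W(\G')+\log\cond(\G_{(1)})+2 .
\]
\end{lemma}

\begin{proof}
The row space of $\G_{(1)}$ is a uniformly distributed subspace of $\mathbb{R}^m$. So we can couple $\G'$ with $\G$ in such a way that the row space of $\G'_{(1)}$ is its orthogonal complement. Let the rows of $V$ and $V'$ be orthonormal bases of the two spaces.

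Put $B=I_n\otimes A_r\otimes\cdots\otimes A_2$ and $P=B^TB$. By the inequality of arithmetic and geometric means,
\[
N\min_{A_1}f(A)=\frac m2\log\det(VPV^T)+\text{constant},
\]
and the optimal $A_1^TA_1$ is unique. The same formula holds for $\G'$ with $V'$ in place of $V$. It has the same coefficient $m/2$, because $\G'$ has $(m-p_1)m$ entries. Since $\det P=1$, Jacobi's identity for complementary minors gives
\[
\det(VPV^T)=\det(V'P^{-1}V'^T).
\]
So, up to a constant, the profile log-likelihood of $\G$ at $(A_k)_{k\ge2}$ equals that of $\G'$ at $(A_k^{-T})_{k\ge2}$. This proves regularity. It also shows that every $A\in\Lev(\G)$ satisfies $\log\cond(A_k)\le(p_k-1)^2W(\G')$ for $k\ge2$.

By \eqref{eq:modeone}, it remains to check that $\sum_{k\ge2}(p_k-1)^2\le(p_1-1)^2$. This is clear for $r=2$. For $r\ge3$, let $v=p_3\cdots p_r\ge2$. Then $\sum_{k\ge3}(p_k-1)\le v-1$ and $p_1\ge(p_2v+1)/2$, so
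\[
\sum_{k\ge2}(p_k-1)^2\le(p_2-1)(p_2+v-2)\le\Bigl(\frac{2p_2+v-3}2\Bigr)^2\le\Bigl(\frac{p_2v-1}2\Bigr)^2\le(p_1-1)^2 .
\]
The third inequality is equivalent to $(p_2-1)(v-2)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We first show that
\begin{equation}\label{eq:tail}
\|R(\G)\|_{\psi_1}\le CN^4
\end{equation}
for every regular format. Order the modes so that $p_1\ge\cdots\ge p_r$, and let $m=N/p_1$. If $p_1>m$, no MLE exists. If $p_1=m$ and $r\ge2$, the profile likelihood in the proof of Lemma~\ref{lem:castle} is constant, so the format is not regular. We may therefore apply that lemma repeatedly until $r=1$ or $N\ge2p_1^2$. Each application lowers $\sum_kp_k$, so there are at most $N$ of them. By \eqref{eq:wishart}, together they add at most $CN\log N$ to $\|W(\G)\|_{\psi_1}$.

Consider the final format. If $r=1$, then \eqref{eq:modeone} and \eqref{eq:wishart} bound its radius. If \eqref{eq:reduced} holds, Lemma~\ref{lem:reduced} does. Otherwise $r\ge2$ and
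\[
2p_1^2\le N\le2\sum_{k\ge2}p_k^2 .
\]
We claim that only finitely many regular formats satisfy these inequalities. For $r=2$ they force the format $(p,p;2)$, which is not regular. For $r\ge3$, let $v=np_3\cdots p_r$. Then $N=p_1p_2v$ and $\sum_{k\ge3}p_k^2\le p_2v$. Hence $p_1v\le2p_1+2v$, that is, $(p_1-2)(v-2)\le4$. If $v=2$, the format is $(p,p,2;1)$, which is not regular. If $p_1=2$, then $n2^r\le8(r-1)$, which has finitely many solutions. In all other cases $p_1\le6$ and $v\le6$. This proves the claim.

For each of these finitely many formats, $\|R(\G)\|_{\psi_1}$ is finite. Indeed, $e^{R(\X)}$ is a semialgebraic function of $\X$, and it is finite almost everywhere by Lemma~\ref{lem:growth}. It therefore satisfies a polynomial equation $\sum_{i\le\ell}a_i(\X)e^{iR(\X)}=0$ with $\ell\ge1$ and $a_\ell\not\equiv0$. Cauchy's bound on roots gives $e^R\le1+\sum_{i<\ell}|a_i|/|a_\ell|$. For a nonconstant polynomial $a$ we have $\Prob(|a(\G)|\le s)\le C_as^{1/\deg a}$ (Carbery and Wright, 2001). Thus $R(\G)$ has an exponential tail.

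Since $W\le R$ for the final format, the original format has $\|W(\G)\|_{\psi_1}\le CN^2\log^2N$. Also $R\le W\sum_kp_k^2\le rNW$. This proves \eqref{eq:tail}.

Finally, the density of $\X$ in \eqref{eq:model} with respect to the law of $\G$ is
\[
\sigma^{-N}\exp\Bigl(\frac{\|x\|^2}2-\frac{\|x-\X_0\|^2}{2\sigma^2}\Bigr)\le e\,\sigma^{-N},
\]
because $\|x\|^2/2\le\|x-\X_0\|^2+1$ and $\sigma\le1/2$. Hence $\Prob(R(\X)>t)\le2e\,\sigma^{-N}\exp(-t/(CN^4))$. This gives the bound on $R(\X)$, and Theorem~\ref{thm:conv}(b) gives the number of steps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:backward}]
Rescale so that $1/2\le\|\X_0\|\le1$. Let $\X=\X_0+\sigma\G$, where $\sigma$ is a power of two of order $\eps\sqrt{\delta/N}$, small enough that $\|\sigma\G\|\le\eps/4$ with probability at least $1-\delta/3$. By Theorem~\ref{thm:all}, with probability at least $1-\delta/3$ we have $R(\X)\le R_0:=CN^5\log(N/\eps\delta)$.

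The algorithm generates only polynomially many digits of $\G$, which can be done with failure probability at most $\delta/3$. It obtains a rational $\X'$ with
\[
\|\X'-\X\|\le\min\Bigl(\frac\eps4,\ \frac{e^{-9R_0}\|\X\|}{2N}\Bigr).
\]
Let $f'$ be the objective of $\X'$. Then $|f'-f|\le1/N$ wherever $D(A)\le9R_0$. On the set $\{d(\cdot,\hat A)=8R_0\}$ we have $f\ge f^*+4/N$ by \eqref{eq:growth}. So $f'\ge f'(\hat A)+2/N$ on this set and, by convexity, beyond it. Therefore $R(\X')\le9R_0$.

Now run the trust region method on $\X'$ to accuracy $\eps/8$. By Theorem~\ref{thm:conv}, it takes polynomially many steps, and by \eqref{eq:growth} all iterates satisfy $D(A)\le D_0$ for a polynomial bound $D_0$. Determinants need not be normalized exactly, since $\Omega(A)$ and the steps are unchanged when a factor $A_k$ is rescaled. A step evaluates rational functions, minimizes a convex quadratic over a Euclidean ball, and exponentiates matrices of norm at most one. Each of these can be done to $b$ bits in time polynomial in $b$, $D_0$ and the length of $\X'$. As $f'$ is $1$-Lipschitz, rounding adds at most $N^Ce^{CD_0}2^{-b}$ to the right side of \eqref{eq:contract}. These errors accumulate to at most $4/s$ times that amount, so polynomially many bits suffice. The algorithm returns $\X'$ and the factors of $\Omega(A)$.
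\end{proof}

Theorem~\ref{thm:ff} rests on a lower bound for blocks of the perturbed tensor. Call a tuple of integers $j=(j_1,\ldots,j_r)$ with $1\le j_k\le p_k$ \emph{large} if
\[
\nu(j):=nj_1\cdots j_r\ \ge\ 2\,\omega(j),\qquad\omega(j):=\sum_kp_k\min(j_k,p_k-j_k).
\]
Here $\nu(j)$ is the number of entries in a block of size $j$, and $\omega(j)$ bounds the number of parameters needed to choose its subspaces.

\begin{lemma}\label{lem:blocks}
Let $\X$ be as in \eqref{eq:model} and $L=C\log(N/\sigma\delta)$. With probability at least $1-\delta$, we have $4\sqrt N\|\X\|\le e^L$, and
\[
\|\X\times_1P_1\cdots\times_rP_r\|\ge e^{-L}
\]
for all orthogonal projections $P_k$ whose ranks form a large tuple.
\end{lemma}

\begin{proof}
With probability at least $1-\delta/2$, $\|\X\|\le K_0:=1+\sqrt{2N/\delta}$. Let $s=\sigma^2\delta^2/(96rK_0N^{5/2})$, and fix a large tuple $j$.

Describe each $P_k$ by an orthonormal basis of its range or of its kernel, whichever is smaller. Cover these bases by nets of Frobenius radius $s/(2rK_0)$. This gives at most $(6rK_0\sqrt N/s)^{\omega(j)}$ tuples of projections. If $\|\X\|\le K_0$ and some block has norm at most $s$, then a block from the net has norm at most $2s$. For a fixed block, that event has probability at most $(2s/\sigma)^{\nu(j)}$. Since $\omega(j)\le\nu(j)/2$, the union bound is at most
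\[
\bigl(24rK_0\sqrt N\,s/\sigma^2\bigr)^{\nu(j)/2}=(\delta/2N)^{\nu(j)}\le\delta/2N .
\]
There are at most $N$ tuples $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ff}]
Both hypotheses imply $N\ge2\pmax^2$, so $f^*>-\infty$ almost surely. We work on the event of Lemma~\ref{lem:blocks}. Fix $A\in\Lev(\X)$. Let $t_k(1)\ge\cdots\ge t_k(p_k)$ be the logarithms of the singular values of $A_k$, which sum to zero. Put $z=-f(A)$. Since $f(A)\le f(I)+1$, we have $z\ge-L$.

In the bases of singular vectors, the entries of the unit tensor $\Y$ with mode indices $(w_1,\ldots,w_r)$ are those of $\X$ multiplied by $\exp(z+\sum_kt_k(w_k))$. This gives two inequalities. First, consider the block $\{w_k\le j_k\text{ for all }k\}$. Lemma~\ref{lem:blocks} shows that
\begin{equation}\label{eq:up}
z+\sum_kt_k(j_k)\le L\qquad\text{if $j$ is large.}
\end{equation}
Second, for any mode $l$ and any indices $i_1,\ldots,i_r$,
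\begin{equation}\label{eq:low}
z+\sum_kt_k(i_k)\ge-L\qquad\text{if}\quad\sum_{k\ne l}\frac{i_k-1}{p_k}\le\frac{p_l-i_l+1}{56\,p_l}.
\end{equation}
To see this, note that by Lemma~\ref{lem:marginal} each slice of $\Y$ along mode $k$ has squared norm between $1/(7p_k)$ and $4/p_k$. So the block $\{w_k\ge i_k\text{ for all }k\}$ of $\Y$ has squared norm at least
\[
\frac{p_l-i_l+1}{p_l}\Bigl(\frac17-\frac4{56}\Bigr)\ge\frac1{14N}.
\]
Its norm is also at most $\exp(z+\sum_kt_k(i_k))\|\X\|$, and \eqref{eq:low} follows.

For $0\le\alpha<1$, define the upper and lower quantiles
\[
a(\alpha)=\max_k\,t_k(\lfloor\alpha p_k\rfloor+1)_+,\qquad b(\alpha)=\max_k\,\bigl(-t_k(p_k-\lfloor\alpha p_k\rfloor)\bigr)_+ .
\]
Let $T=a(0)=\max_kt_k(1)$. Then $a(\alpha)=T$ for $\alpha<1/\pmax$. We bound $T$ in three steps.

\emph{Step 1: a recursion.} Let $M=N/(4r\pmax^2)\ge1$, and suppose $M\alpha\le1/(2r)$. Fix $k$. Take $j_k=\lfloor\alpha p_k\rfloor+1$ and $j_l=p_l-\lfloor M\alpha p_l\rfloor$ for $l\ne k$. With $\alpha'=j_k/p_k>\alpha$,
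\[
\nu(j)\ge\alpha'N\Bigl(1-\frac1{2r}\Bigr)^{r-1}\ge\frac{\alpha'N}2,\qquad\omega(j)\le\alpha'rM\pmax^2=\frac{\alpha'N}4 .
\]
So $j$ is large, and \eqref{eq:up} gives
\[
t_k(j_k)\le L-z+(r-1)\,b(M\alpha).
\]
Next, for $0\le\beta<1$, apply \eqref{eq:low} with $i_l=p_l-\lfloor\beta p_l\rfloor$ and $i_k=\lfloor\beta p_k/(56r)\rfloor+1$ for $k\ne l$. Since $L+z\ge0$, it gives
\begin{equation}\label{eq:b}
b(\beta)\le L+z+(r-1)\,a\bigl(\beta/(56r)\bigr).
\end{equation}
Put $\Lambda=M/(56r)$ and $\kappa=(r-1)^2$. Combining the last two displays, we obtain
\begin{equation}\label{eq:rec}
a(\alpha)\le rL+(r-2)z+\kappa\,a(\Lambda\alpha)\qquad\text{if }\Lambda\alpha\le\frac1{112r^2}.
\end{equation}

\emph{Step 2: the starting quantile.} Let $0<\theta\le1/(112r^2)$ satisfy
\begin{equation}\label{eq:theta}
N\theta^{r-1}\ge2r\pmax^2 .
\end{equation}
Take $j_k=\lfloor\theta p_k\rfloor+1$ for all $k$. Then $\nu(j)\ge N\theta^{r-1}j_k/p_k$ for each $k$. Averaging over $k$ shows that $j$ is large. Since each $t_k$ sums to zero and is at most $T$, we have $t_k(j_k)\ge-\theta T/(1-\theta)\ge-2\theta T$. Now \eqref{eq:up} and $z\ge-L$ give
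\begin{equation}\label{eq:base}
z\le L+2r\theta T,\qquad a(\theta)\le2L+2r\theta T .
\end{equation}

\emph{Step 3: iteration.} Let $J\ge1$ be an integer with $\Lambda^J>\pmax$. Apply \eqref{eq:rec} $J$ times, starting from $\alpha=\theta\Lambda^{-J}$, and insert \eqref{eq:base}. This gives
\[
T\le4rJ\kappa^JL+2r\theta\kappa^J\bigl(1+(r-2)J\bigr)\,T .
\]
Choose
\[
\theta=\min\Bigl\{\frac1{112r^2},\ \frac1{4r\kappa^J(1+(r-2)J)}\Bigr\}.
\]
Provided \eqref{eq:theta} holds, we get $T\le8rJ\kappa^JL$. By \eqref{eq:b} and \eqref{eq:base}, $b(0)\le2L+rT$. Therefore
\[
D(A)\le r\bigl(T+b(0)\bigr)\le Cr^3J\kappa^JL .
\]

In case (a), take $J=\lfloor1/c\rfloor+1$. Then $\theta$ depends only on $r$ and $c$. If $C(r,c)$ is large, the hypothesis $N\ge C\pmax^{2+c}$ gives both $\Lambda\ge\pmax^c$ and \eqref{eq:theta}.

In case (b), $\kappa=1$ and $\theta=1/448$, whatever the value of $J$. If $C$ is large, then \eqref{eq:theta} holds and $\Lambda\ge(N/\pmax^2)^{1/2}$. We can take $J=\lfloor2\log\pmax/\log(N/\pmax^2)\rfloor+1$.

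This proves both bounds on $R(\X)$. The bounds on the number of sweeps follow from Theorem~\ref{thm:conv}(a).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gmlm}]
Let $f$ be the objective of $\X$. The objective of $\Res$ is at least $f$, so it is bounded below whenever $f$ is. Every $A\in\Lev(\Res)$ satisfies $f(A)\le\log K+1$.

Suppose the format of $\X$ is regular, and let $R=R(\X)$. With probability at least $1-\delta/2$ we have $\|\X\|\ge\sigma\delta/2$, and then $f^*\ge\log(\sigma\delta/2)-R$. By \eqref{eq:growth},
\[
D(A)\le R+2RN\bigl(R+\log(2eK/\sigma\delta)\bigr).
\]
Theorem~\ref{thm:all} with $\delta/2$ gives the first claim.

For the second claim, repeat the proof of Theorem~\ref{thm:ff} with $\Res$ in place of $\X$ and $L=C\log(NK/\sigma\delta)$. Inequality \eqref{eq:up} still holds, because every block of $\Res$ contains the corresponding block of $\X$. Inequality \eqref{eq:low} and the bound $z\ge-L$ use only Lemma~\ref{lem:marginal} and $\|\Res\|\le K$. The rest of the proof is unchanged.
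\end{proof}

\end{document}
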